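\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\medskip\noindent{\it #1:\/} }{\hfill\rule{1.1ex}{1.1ex}\medbreak}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\BP}{\mathbb P}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{{\cal P}}
\newcommand{\FF}{{\cal F}}
\newcommand{\DD}{{\cal D}}
\newcommand{\vr}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[1]{\smallskip\noindent\underline{Step #1}:}

\title{Universality of the Pearcey process for non-intersecting diffusions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
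\tableofcontents
\vspace*{1cm}

Many particles on the line, forbidden to meet, fill out a region of space-time whose time slices are unions of intervals. Where two intervals merge, the boundary of the region typically has a cusp. Adler and van Moerbeke \cite{AvM} proposed that the infinite-dimensional diffusion seen near a singularity depends on nothing but the type of the singularity, and they derived a PDE for the one attached to the simplest cusp, the Pearcey process. This paper proves that universality for cusps. The starting points and the end points are both general, and Brownian motion is replaced by a general one-dimensional diffusion.

The Pearcey kernel goes back to Br\'ezin and Hikami \cite{BH}, and the process to \cite{TW,OR}; see also \cite{BK}. For Brownian paths the Pearcey limit is known when one end of the ensemble is free or reduced to a point, so that the model is a Gaussian matrix with external source. Two targets are treated in \cite{AOvM} and general configurations in \cite{CNV,NV}. It is also known for Wigner-type matrices at a fixed time \cite{EKS} and for lozenge tilings of polygons \cite{HYZ}. For Brownian bridges with general data at both ends, there are results at regular edges \cite{H} and in the bulk \cite{AH1}. Regular edges of Dyson's Brownian motion in an analytic potential are treated in \cite{HXX}. We know of no Pearcey limit in the literature for general diffusions, where even the one-particle transition density has no formula.

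Here is the model. Let $a_1\le\dots\le a_N$ and $b_1\le\dots\le b_N$, and let $V(t,x)$ be smooth on $[0,1]\times\R$. All three may depend on $N$, subject to
$$|a_i|,\ |b_i|,\ |V'|,\ |V''|\le L,$$
where primes are $x$-derivatives. Take $N$ Brownian bridges of diffusivity $1/N$ from $a$ to $b$, condition them not to meet for $0<t<1$, and reweight their law by
\begin{equation}\label{weight}
\exp\Bigl(-N\sum_{i=1}^N\int_0^1V(t,x_i(t))\,dt\Bigr).
\end{equation}
The resulting paths $x_1(t)<\dots<x_N(t)$ will be called \emph{the ensemble}. As shown in section 1, this covers the non-intersecting bridges of any diffusion with generator
\begin{equation}\label{gen}
\frac{\varsigma(t,\xi)^2}{2N}\partial_\xi^2+\beta(t,\xi)\partial_\xi-NU(t,\xi),
\end{equation}
where $\varsigma>0,\beta,U$ are bounded with bounded derivatives and $\varsigma=1$ for large $|\xi|$.

Fix a label $k=k_N$, with $k/N$ bounded away from $0$ and $1$. The hypotheses concern only the macroscopic shape of the ensemble. In them, $C,\delta>0$ and $\nu>1/2$ are constants, integer parts are omitted, and ``w.h.p.'' means with probability tending to $1$.

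\begin{itemize}
\item The ensemble has a \emph{regular gap} at $k$ at time $t$ if, for each fixed $s\in(0,\delta)$, w.h.p.
$$x_{k+1}-x_k\ge 1/C,\qquad x_k-x_{k-sN}\le Cs^\nu,\qquad x_{k+sN}-x_{k+1}\le Cs^\nu .$$
Square-root edges without outliers have $\nu=2/3$.
\item It is \emph{liquid} at $k$ at time $t$ if, for all fixed $-\delta<s<s'<\delta$, w.h.p.
$$x_{k+s'N}-x_{k+sN}\le C(s'-s).$$
This says that the density near $x_k$ is bounded below.
\end{itemize}
We use times $0<t_1<t_2<t_3<1$ such that, for some constant $\kappa>0$,
\begin{equation}\label{conj}
V''\ge-\kappa^2\ \text{ on }[t_1,t_3]\times\R,\qquad \kappa(t_3-t_1)<\pi .
\end{equation}
This holds for every $V$ once $t_3-t_1<\pi/\sqrt L$. No convexity is required of $V$.

\medskip
The {\bf first question} is how the conditioning on the future acts on the particles. The ensemble solves
\begin{equation}\label{sde}
dx_i=\frac{dB_i}{\sqrt N}+\Bigl(\frac1N\sum_{j\ne i}\frac1{x_i-x_j}+v_i(t,x)\Bigr)dt,
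\end{equation}
where $v_i$ is the logarithmic derivative of a ratio of $N\times N$ determinants and depends on all the particles. Near a label that later becomes liquid, it is as regular as a Lipschitz external field.

\begin{theorem}\label{T1}
Assume \eqref{conj} and that the ensemble is liquid at $k$ at time $t_3$. For every $t'<t_3$ there are $C,\delta'>0$ such that w.h.p., for all $t\in[t_1,t']$ and all $i,j$ within $\delta'N$ of $k$,
$$|v_i-v_j|\le C|x_i-x_j|+CN^{-1/3}.$$
\end{theorem}

The {\bf second question} is what one sees when a gap closes. The \emph{Pearcey process} $\PP(s)$, $s\in\R$, is the determinantal process with kernel
\begin{multline}\label{pearcey}
\K(s,x;t,y)=-\frac{{\bf 1}_{s>t}}{\sqrt{2\pi(s-t)}}\,e^{-\frac{(x-y)^2}{2(s-t)}}\\
+\frac1{(2\pi i)^2}\int_{i\R}dw\int_{\cal X}dz\,
\frac{e^{-\frac{w^4}4-\frac{tw^2}2-yw+\frac{z^4}4+\frac{sz^2}2+xz}}{w-z}.
\end{multline}
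Here $\cal X$ consists of two rays from $\pm\infty e^{i\pi/4}$ to $0$ and two rays from $0$ to $\pm\infty e^{-i\pi/4}$. Up to linear changes of time and space, this is the process of \cite{AvM}. The main result is the following.

\begin{theorem}\label{T2}
Assume \eqref{conj}. Suppose that at the label $k$ the ensemble has a regular gap at time $t_1$ and is liquid at times $t_2$ and $t_3$. Then there are deterministic times $t_N\in(t_1,t_3)$, affine functions $\Lambda_N$, and numbers $\gamma_N$ bounded away from $0$ and $\infty$, with the following properties.
\begin{enumerate}
\item[(a)] The gap closes in a cusp: w.h.p.
$$x_{k+1}(t)-x_k(t)\asymp(t_N-t)^{3/2}\qquad\text{for } t_1\le t\le t_N-N^{-2/5},$$
and $x_k(t_N)-\Lambda_N(t_N)\to0$ in probability.
\item[(b)] The point processes
$$\Bigl\{\gamma_N^{-1/4}N^{3/4}\bigl(x_i(t)-\Lambda_N(t)\bigr)\Bigr\}_{1\le i\le N},\qquad t=t_N+\gamma_N^{1/2}N^{-1/2}s,$$
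converge in law to $\PP(s)$, jointly for any finite set of $s$.
\end{enumerate}
\end{theorem}

In particular, the joint probabilities of avoiding bounded windows converge to those of the Pearcey process, which solve the PDE of \cite{AvM}. The shape of the cusp is a conclusion of the theorem. Reversing time gives the same statement for a gap that opens. Hypotheses of this kind cannot be dispensed with: stray particles in the gap can deform the limit \cite{ADvMV}, and groups that touch and separate again give the tacnode process \cite{DKZ}.

In the setting of \cite{AvM}, where the particles travel from $p$ points to $q$ points, the hypotheses can be read off from the end points.

\begin{theorem}\label{T3}
Suppose $V''\ge-\kappa^2$ with $\kappa<\pi$. Suppose that, for some $\delta>0$, the $a_i$ are constant on $(k-\delta N,k]$ and on $(k,k+\delta N]$, that $a_{k+1}-a_k\ge\delta$, and that the $b_i$ are constant on $(k-\delta N,k+\delta N]$. Then the conclusions of Theorem \ref{T2} hold for suitable $t_1,t_3$.
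\end{theorem}

So, for any $p$ and $q$, two neighbouring groups that share a target near their common boundary merge through a Pearcey process, and so do, in reversed time, two groups that share a starting point. Edges, the bulk and tacnodes are not treated here, and we do not give formulas for $t_N,\Lambda_N,\gamma_N$.

Theorem \ref{T1} comes from comparing gaps with an ensemble whose targets are equally spaced (sections 2 and 3). It lets us follow the gap through all scales (section 4) and then couple the ensemble with a Hermitian Brownian motion (section 5). This gives a Pearcey process around a \emph{random} centre. In section 6 the centre is shown to be deterministic, by superposing two independent copies of the ensemble.

Constants $C,c>0$ do not depend on $N$, and $f\asymp g$ means $cg\le f\le Cg$. An event is \emph{overwhelming} if its complement has probability $O(N^{-D})$ for every $D$.

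\section{Non-intersecting diffusions as a continuous chain of Hermitian matrices}

For the diffusion \eqref{gen}, set $x=\int_0^\xi du/\varsigma(t,u)$. Then $dx=N^{-1/2}dB+f(t,x)dt$, where $f$ and its derivatives are bounded. Let $F'=f$. By the formulas of Girsanov and It\^o, the bridges of this process are Brownian bridges reweighted by \eqref{weight}, with
$$V=U+\partial_tF+\tfrac12f^2+\tfrac1{2N}f' .$$
The change of variable is smooth and increasing, and $\Lambda_N$ will have slope $O(\log N)$. Hence Theorem \ref{T2} also holds in the variable $\xi$, with an affine centering and the unit of length multiplied by the value of $\varsigma$ at the cusp.

Let $W(t)$ be the Hermitian Brownian motion with $\E|W_{ij}(t)|^2=t/N$. Let $h_Z(t,M)$ be its transition density from $(t,M)$ to $(\bar t,Z)$, with the Feynman--Kac weight $\exp(-N\int\Tr V(s,M_s)ds)$. Writing the path as a straight line plus a Brownian bridge, and differentiating, gives
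\begin{equation}\label{grad}
\frac1N\nabla\log h_Z(t,M)=\frac{Z-M}{\bar t-t}-\E\int_t^{\bar t}\frac{\bar t-s}{\bar t-t}\,V'(s,M_s)\,ds .
\end{equation}
The expectation is over the reweighted bridge. The last term has operator norm at most $L(\bar t-t)/2$.

Take $\bar t=1$, and let $h$ be the average of $h_Z$ over the matrices $Z$ with spectrum $b$. It depends only on the eigenvalues $x$ of $M$. Apply the Harish-Chandra--Itzykson--Zuber formula to each link of a time-discretized chain and pass to the limit. This shows that $h\prod_{i<j}(x_j-x_i)$ is proportional to the Karlin--McGregor determinant $\det p(t,x_i;1,b_j)$ of the one-particle kernel $p$ \cite{KM}. The ensemble is therefore the eigenvalue process of
\begin{equation}\label{msde}
dM=dW+{\bf v}\,dt,\qquad {\bf v}=N^{-1}\nabla\log h,\qquad M_0=\operatorname{diag}(a).
\end{equation}
This description is continuous in $a$ and $b$, and it defines the ensemble when end points coincide. The matrix $\bf v$ is diagonal in the eigenbasis of $M$, with entries the $v_i$ of \eqref{sde}. We write $\FF_t$ for the filtration of $M$.

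By \eqref{grad}, $\|{\bf v}\|\le C(1+\|M\|)$ up to any fixed time less than $1$. Gronwall's inequality and the Gaussian tail of $\|W\|$ show that, up to such a time and with overwhelming probability,
\begin{equation}\label{apriori}
\|M_t\|+\|{\bf v}_t\|\le C,\qquad \|M_t-M_s\|\le C|t-s|^{1/2}+N^{-2}.
\end{equation}

At a fixed time, $M$ has an approximate Gaussian component on every scale.

\begin{lemma}\label{gauss}
Let $2\tau<\min(t,1-t)$. On an enlarged probability space,
$$M_t=Y+\sqrt\tau\,W'+E,\qquad \|E\|\le2L\tau^2,$$
where $W'$ has the law of $W(1)$ and is independent of $Y$.
\end{lemma}

\begin{proof}
Condition on $M_{t\pm2\tau}$ and let $Y$ be their average. By \eqref{grad} and its time reversal, the conditional density $\varrho$ of $M_t$ satisfies
$$\tau N^{-1}\nabla\log\varrho(X)=Y-X+E(X),\qquad \|E(X)\|\le2L\tau^2 .$$
So $\varrho$ is stationary for $dX=(Y-X+E(X))du+\sqrt{2\tau}\,dW(u)$. The stationary solution obeys
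$$X_0=Y+\sqrt{2\tau}\int_{-\infty}^0e^u\,dW(u)+\int_{-\infty}^0e^uE(X_u)\,du,$$
which is the required decomposition.
\end{proof}

\section{Comparison of gaps and superposition of two copies}

For $V=0$, part (iii) of the next lemma is due to Corwin and Hammond \cite{CH}, and the monotonicity of gaps to Aggarwal and Huang \cite{AH2}. We need a version with potentials. All paths have diffusivity $1/N$, whatever their number.

\begin{lemma}\label{comp}
On a time interval of length $l$, let $x$ be an ensemble with potential $V$. Let $\tilde x$ be an ensemble with labels in a subinterval $I$ of the labels of $x$, and with potential $qx^2/2$, where $q>-\pi^2/l^2$. The potential $V$ may also be of this form.
\begin{enumerate}
\item[(i)] Suppose $V''\ge q$, and that the initial and final gaps of $x$ inside $I$ are at most those of $\tilde x$. Then at each time the gaps of $x$ inside $I$ are jointly stochastically dominated by those of $\tilde x$.
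\item[(ii)] Suppose $V''\le q$, that $I$ contains all labels, and that the initial and final gaps of $x$ are at least those of $\tilde x$. Then the reverse domination holds.
\item[(iii)] The positions $\tilde x_i$ are stochastically increasing in the end points.
\end{enumerate}
\end{lemma}

\begin{proof}
By continuity we may assume that the end points are distinct. Discretize time with mesh $\Delta$. On strictly ordered configurations $(x_i^m)$ consider the Gibbs measure with energy
$$N\sum_{i,m}\Bigl(\frac{(x_i^{m+1}-x_i^m)^2}{2\Delta}+\Delta V(m\Delta,x^m_i)\Bigr)+\vr\sum_{i,m}(x^m_{i+1}-x^m_i)^{-2}.$$
It converges to the ensemble as $\vr\to0$ and then $\Delta\to0$. Its Langevin dynamics stays in the ordered region and is ergodic. Under it, the gap $d_i^m=x^m_{i+1}-x^m_i$ has drift
\begin{multline*}
\frac N\Delta(d_i^{m+1}-2d_i^m+d_i^{m-1})-N\Delta\bigl(V'(x^m_{i+1})-V'(x^m_i)\bigr)\\
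+\varphi(d^m_{i-1})-2\varphi(d^m_i)+\varphi(d^m_{i+1}),
\end{multline*}
where $\varphi(r)=-2\vr r^{-3}$ is negative and increasing, and terms involving absent gaps are omitted.

The gaps of $\tilde x$ solve a closed system in which each drift is increasing in the other variables. Drive $x$ and $\tilde x$ by the same additive noise. In case (i) the gaps of $x$ form a subsolution of this system, since the additional terms $\varphi$ at the ends of $I$ are negative. In case (ii) they form a supersolution. The comparison theorem for cooperative systems shows that an initial ordering persists, and it passes to the invariant measures. The system for the positions is cooperative too, which gives (iii).
\end{proof}

\begin{lemma}\label{dens}
With overwhelming probability, for all $t\in[t_1,t_3]$, every interval of length $r\ge N^{-9/10}$ contains at most $CNr$ particles.
\end{lemma}

\begin{proof}
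Use (ii) on $[0,1]$, with $q=L$ and all end points of $\tilde x$ at $0$. Then $\tilde x(t)$ is a GUE spectrum whose variance is bounded below. Its number of points in an interval of length $r$ is a sum of independent Bernoulli variables with total mean at most $CNr$. So, with overwhelming probability, $\tilde x_j-\tilde x_i\ge c(j-i)/N$ whenever $j-i\ge N^{1/20}$. This event is increasing in the gaps, so it holds for $x$. A union bound over a fine grid of times and \eqref{apriori} finish the proof.
\end{proof}

Now take two independent copies $x,x'$ of the ensemble. At a given time, call the $2N$ points of both copies their \emph{union}, and think of the copy to which a point belongs as its \emph{colour}. For an interval $I$ at that time, put
$$\DD(I)=\#\{x_i\in I\}-\#\{x'_i\in I\}.$$
The next lemma is a continuous form of the loop decomposition of double dimers \cite{Ke} and of cluster swapping \cite{Sh}.

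\begin{lemma}\label{loops}
Fix finitely many times in $(0,1)$. The points of the unions at these times can be randomly partitioned into ``loops'' with the following property. Given the unions and the loops, each loop has two possible colourings, chosen by independent fair coins, and at each time the points of a loop alternate in colour along the line.
\end{lemma}

\begin{proof}
Assume first that the $a_i$ are distinct, and likewise the $b_i$. Add the times $0$ and $1$, at which each point is listed twice. We allow all colourings in which the two members of such a pair have opposite colours.

For consecutive times, let $A$ be the $2N\times2N$ matrix of values of $p$ between the two unions. It is totally nonnegative \cite{KM}. The weight of a colouring is the product, over consecutive times, of complementary minors $\det A_{S,S'}\det A_{S^c,S'^c}$.

Rhoades and Skandera \cite{RS} prove that
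$$\det A_{S,S'}\det A_{S^c,S'^c}=\sum_\pi\operatorname{Imm}_\pi(A),$$
where the Temperley--Lieb immanants $\operatorname{Imm}_\pi(A)$ do not depend on $S,S'$ and are nonnegative for totally nonnegative $A$. The sum runs over the noncrossing perfect matchings $\pi$ of the $2N$ left and $2N$ right points in which arcs between opposite sides join equal colours, and arcs within one side join opposite colours.

Sample the matchings with these weights and join the pairs at times $0$ and $1$. This produces disjoint simple closed curves. Given the curves, all compatible colourings have equal weight. They correspond to orientations of the curves, the colour of a point being the direction in which its time slice is crossed. By the Jordan curve theorem, these directions alternate along the slice. There are finitely many possible loop structures, so the statement passes to the limit of coinciding end points.
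\end{proof}

Let $I$ be an interval at one of the chosen times; both the time and $I$ may depend on the unions. Then $\DD(I)$ is a sum of ${\mathfrak n}(I)$ independent signs, where ${\mathfrak n}(I)$ is the number of loops with an odd number of points in $I$. Hoeffding's inequality gives two consequences.

\begin{itemize}
\item[(L1)] At a fixed time, $\sup_I|\DD(I)|\le\vr N$ with overwhelming probability. Hence the number of $x_i$ in a fixed half-line is within $\vr N$ of its median with overwhelming probability.
\item[(L2)] A block of $r$ consecutive points of the union, selected by looking at the unions only, has a single colour with probability at most $2e^{-r/2}$.
\end{itemize}

We also need the following.

\begin{lemma}\label{subadd}
If a deterministic interval $I$ is partitioned into deterministic intervals $I_1,\dots,I_m$, then
$$\BP\Bigl(\DD(I)^2>R\sum_j\bigl(1+\DD(I_j)^2\bigr)\Bigr)\le CR^{-1/4},$$
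with an absolute constant $C$.
\end{lemma}

\begin{proof}
Condition on the loops, and note that ${\mathfrak n}(I)\le\sum_j{\mathfrak n}(I_j)$. Put $\vr=R^{-1/2}$. Each event $1+\DD(I_j)^2<\vr\,{\mathfrak n}(I_j)$ has probability at most $C\sqrt\vr$. By Markov's inequality, outside an event of probability $C\sqrt\vr$, the indices $j$ for which it occurs carry at most half of $\sum_j{\mathfrak n}(I_j)$. In that case $\sum_j(1+\DD(I_j)^2)\ge\vr\,{\mathfrak n}(I)/2$. Finally, Chebyshev's inequality gives $\BP(\DD(I)^2>R\vr\,{\mathfrak n}(I)/2)\le2/(R\vr)$.
\end{proof}

\section{The drift near a label that becomes liquid}

We first upgrade the macroscopic hypothesis at time $t_3$ to a mesoscopic one.

\begin{proposition}\label{bulk}
If the ensemble is liquid at $k$ at time $t_3$, there are $A,\delta'>0$ such that, with overwhelming probability, for all $i<j$ within $2\delta'N$ of $k$,
\begin{equation}\label{spacing}
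x_j(t_3)-x_i(t_3)\le A\,\frac{j-i}N+AN^{-1/3}.
\end{equation}
\end{proposition}

\begin{proof}
Let $m(z)=N^{-1}\sum_i(x_i(t_3)-z)^{-1}$. By Lemma \ref{dens}, for $\Im z\ge N^{-1/3}$ we have $\Im m\le C$ and $|m|\le C\log(2+1/\Im z)$.

\step1 Fix $c_0>0$. We claim that if $y_0$ is small and $N^{-1/3}\le y\le y_0$, then with overwhelming probability, for all bounded $E$,
\begin{equation}\label{scale}
\Im m(E+2iy)\ge c_0\quad\Longrightarrow\quad|m(E+iy)-m(E+2iy)|\le y^{1/4}.
\end{equation}
Put $\vr=y^{1/3}$ and apply Lemma \ref{gauss} with $\tau=\vr^2$. Let $m^\tau$ and $m_Y$ be the Stieltjes transforms of $Y+\sqrt\tau W'$ and of $Y$. Let $\bar m=\E[m^\tau|Y]$, and let $\mu_Y$ be the spectral measure of $Y$.

Let $\Im z\ge y$. Weyl's inequality gives $|m-m^\tau|\le C\tau^2/y=C\vr$. Gaussian concentration and a net in $z$ give $|m^\tau-\bar m|\le N^{-1/4}$. For the resolvent $G$ of $Y+\sqrt\tau W'$, Gaussian integration by parts gives, conditionally on $Y$,
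$$(Y-z-\tau\bar m)\,\E G=1+\tau\,\E[(m^\tau-\bar m)G].$$
Multiply by $(Y-z-\tau\bar m)^{-1}$, take the normalized trace, and bound the resulting covariance by the Gaussian Poincar\'e inequality. The error is at most $\tau^2N^{-2}y^{-5}\le\vr$. So, for bounded $z$ with $\Im z\ge y$,
\begin{equation}\label{subord}
|m-\bar m|+|\bar m-m_Y(z+\tau\bar m)|\le C\vr .
\end{equation}

Put $R=\log^2(1/y)$. For $r\ge\tau R$ and $z=E+ir$ we have $|\tau\bar m|\le r/2$. Hence \eqref{subord} and $\Im m\le C$ give
\begin{equation}\label{muY}
\mu_Y([E-r,E+r])\le Cr\qquad(r\ge\tau R).
\end{equation}

For $j=1,2$ let $z_j=E+ijy$, $\zeta_j=z_j+\tau\bar m(z_j)$ and $f_j(x)=(x-\zeta_j)^{-1}$. Under the premise of \eqref{scale}, $\Im m(z_j)\ge c_0/2$, so $\Im\zeta_j\asymp\tau$. By \eqref{subord},
$$\tau\int|f_j|^2d\mu_Y=\frac{\tau\Im m_Y(\zeta_j)}{\Im\zeta_j}=1+O(\vr).$$
Also $|m'|\le\Im m/\Im z$ gives $|\zeta_1-\zeta_2|\le C\tau$, so that $|f_1|\asymp|f_2|$. By \eqref{muY}, the region $|x-E|>\tau R$ contributes $O(1/R)$ to the last display, and the remaining region has mass at most $C\tau R$. The Cauchy--Schwarz inequality then gives $\int|f_1f_2|^2d\mu_Y\ge c\tau^{-3}/R$.

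With $Q=\int f_1f_2\,d\mu_Y$, we obtain
$$\Re(1-\tau Q)=\frac\tau2|\zeta_1-\bar\zeta_2|^2\int|f_1f_2|^2d\mu_Y+O(\vr)\ge\frac cR .$$
Subtracting \eqref{subord} at the two points gives
$$(1-\tau Q)(\bar m(z_1)-\bar m(z_2))=(z_1-z_2)Q+O(\vr)=O(\vr).$$
So $|m(z_1)-m(z_2)|\le CR\vr$, which proves \eqref{scale}.

\step2 By (L1), the counting function of $x(t_3)$ is overwhelmingly close, on the macroscopic scale, to that of one typical configuration. Choose this configuration to satisfy the liquid inequalities and Lemma \ref{dens}, and let $e$ be its $k$-th point. Then there are $c_0,\delta'>0$, independent of the small number $y_0$, such that with overwhelming probability $\Im m(E+iy_0)\ge2c_0$ for $|E-e|\le c_0$, and the particles with labels within $2\delta'N$ of $k$ lie within $c_0/2$ of $e$.

Take $y_0$ small and iterate \eqref{scale} over dyadic $y$. This gives $\Im m(E+iy)\ge c_0$ for $|E-e|\le c_0$ and some $y\asymp N^{-1/3}$. By Lemma \ref{dens}, particles farther than $A'y$ from $E$ contribute at most $C/A'$ to this quantity. So, for large $A'$, each interval $[E-A'y,E+A'y]$ contains at least $c_0Ny/2$ particles. This implies \eqref{spacing}.
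\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Fix $t\in[t_1,t']$, put $l=t_3-t$, and fix a configuration $x$ at time $t$ that obeys \eqref{apriori} and Lemma \ref{dens}. Let $D_i(b)$ be the total drift at $(t,x)$ of the ensemble conditioned on $x(t_3)=b$, and let $v_i(b)$ be $D_i(b)$ minus the Dyson term.

For two ensembles started from the same positions, a stochastic inequality for $x_j-x_i$, or for $x_i$, at time $t+h$ yields the same inequality for the drifts as $h\downarrow0$. To see this, test against a bounded increasing function that is linear near the starting value. Let $i<j$.

\step1 Compare, by Lemma \ref{comp}(ii), with the potential $Lx^2/2$ and coinciding targets. That ensemble has $v_i=\text{const}-\sqrt L\coth(l\sqrt L)\,x_i$. Hence, for every $b$,
$$v_j(b)-v_i(b)\ge-C(x_j-x_i).$$

\step2 Suppose that $b$ satisfies \eqref{spacing}. Let $I$ be the set of labels within $2\delta'N$ of $k$. Let $\tilde D$ denote the drift of the ensemble that consists of the labels in $I$ alone, in the potential $-\kappa^2x^2/2$. Its one-particle kernel is proportional to
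$$\exp\Bigl(-N\kappa\,\frac{(x^2+y^2)\cos\kappa l-2xy}{2\sin\kappa l}\Bigr).$$
For the equally spaced targets $b^\circ_i=Ai/N$, the Karlin--McGregor determinant is a Vandermonde determinant in exponentials. This gives, with $\mu=\kappa A/(2\sin\kappa l)$,
\begin{equation}\label{coth}
\tilde D_i(b^\circ)=\text{const}-\kappa\cot(\kappa l)\,x_i+\frac1N\sum_{m\in I\setminus\{i\}}\mu\coth\mu(x_i-x_m).
\end{equation}
By \eqref{conj} and $l\ge t_3-t'$, the number $\mu$ is bounded.

Put $b'_i=\min_{m\in I}(b_m+A|i-m|/N)$. This sequence is nondecreasing, has gaps at most $A/N$, and satisfies $b'\le b\le b'+AN^{-1/3}$. Translating all targets by $\eta$ adds $\kappa\eta/\sin\kappa l$ to $\tilde D$. Parts (i), (iii) and (i) of Lemma \ref{comp}, in this order, give
\begin{align*}
D_j(b)-D_i(b)&\le\tilde D_j(b)-\tilde D_i(b)\le\tilde D_j(b')-\tilde D_i(b')+CN^{-1/3}\\
&\le\tilde D_j(b^\circ)-\tilde D_i(b^\circ)+CN^{-1/3}.
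\end{align*}
The function $\mu\coth\mu r-1/r$ has derivative at most $\mu^2/3$. Subtracting the Dyson terms and using \eqref{coth}, we get
$$v_j(b)-v_i(b)\le(x_j-x_i)\Bigl(C+\frac1N\sum_{m\notin I}\frac1{(x_i-x_m)(x_j-x_m)}\Bigr)+CN^{-1/3}.$$
For $i,j$ within $\delta'N$ of $k$, the bracket is bounded by Lemma \ref{dens}.

\step3 By the Chapman--Kolmogorov equation, $v_i=\E[v_i(x(t_3))\,|\,\FF_t]$. By \eqref{grad}, $|v_i(b)|\le C(1+\max_m|b_m|)$. Proposition \ref{bulk} and Doob's maximal inequality show that w.h.p., for all $t$ at once, the targets violating \eqref{spacing} contribute at most $1/N$ to this expectation.
\end{proof}

\section{The closing of the gap}

In sections 4--6 we assume the hypotheses of Theorem \ref{T2}, and we take $t'=(t_2+t_3)/2$ in Theorem \ref{T1}. All processes are stopped if that theorem, \eqref{apriori} or Lemma \ref{dens} fails.

Let $G(t)=(x_k(t),x_{k+1}(t))$ be the gap. With the constants of Theorem \ref{T1}, put
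$$v(t,z)=\min_{|i-k|\le\delta'N}\bigl(v_i+C|x_i-z|\bigr).$$
This function is adapted and Lipschitz in $z$. For $z$ within a small constant distance of $G(t)$,
\begin{equation}\label{lip}
|v_i-v(t,z)|\le C|x_i-z|+CN^{-1/3}\qquad\text{for all }i .
\end{equation}
For labels far from $k$ this holds because $|x_i-z|\ge c$ and $v$ is bounded.

For $z\in G(t)$ define
$$g_p=\frac1N\sum_i(x_i-z)^{-p},\qquad\theta=\frac1{g_2},\qquad\alpha=g_3\theta^3,\qquad J=g_4\theta^4-\frac{2\alpha^2}\theta .$$
The functions $g_2$ and $g_4$ are convex on $G(t)$. The function $\sqrt\theta$ is concave, because $g_3^2\le g_2g_4$, and it vanishes at both ends. Let $\Theta(t)$ be the maximum of $\theta(t,\cdot)$ and $\omega(t)$ the point where it is attained; there $\alpha=0$. Without the drifts $v_i$, the number $\Theta$ would be the remaining lifetime of the gap (compare \cite{Bi,NV}).

Using $g_1$ as a coordinate on $G(t)$, one finds
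\begin{equation}\label{inz}
\frac{dz}{dg_1}=\theta,\qquad\frac{d\theta}{dg_1}=-2\alpha,\qquad\frac{d\alpha}{dg_1}=3J .
\end{equation}
Consequently, if $\Gamma^{-1}\le J\le\Gamma$ between $\omega$ and $z$, then
\begin{equation}\label{cubic}
\alpha^2\le3\Gamma(\Theta-\theta),\qquad|z-\omega|\le C_\Gamma\Theta^{3/2}.
\end{equation}

A \emph{characteristic} is a solution of $\dot z=-g_1(t,z)+v(t,z)$ inside the gap. The use of characteristics for Dyson's Brownian motion follows \cite{HL,AdH}.

To work \emph{at scale $h$} means to measure time in units of $h$ and space in units of $h^{3/2}$, and to put $n=Nh^2$. Then \eqref{sde} and the definition of $g_p$ keep their form, with $1/n$ in place of $1/N$. The quantity $\theta$ is divided by $h$, and $J$ is unchanged. The right side of \eqref{lip} becomes $Ch|x_i-z|+Ch^{-1/2}N^{-1/3}$. Write $u_i=(x_i-z)^{-1}$. Along a characteristic, It\^o's formula gives
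\begin{equation}\label{ito}
dg_p=F_p\,dt-\frac pn\sum_i\bigl(v_i-v(t,z)\bigr)u_i^{p+1}dt-\frac p{n^{3/2}}\sum_iu_i^{p+1}dB_i,
\end{equation}
where
$$F_1=0,\qquad F_2=g_2^2,\qquad F_3=3g_2g_3,\qquad F_4=4g_2g_4+2g_3^2 .$$
The unperturbed system $\dot g_p=F_p$ for $p=2,3,4$ is equivalent to
\begin{equation}\label{free}
\dot\theta=-1,\qquad\dot\alpha=0,\qquad\dot J=0 .
\end{equation}

\begin{lemma}\label{char}
Fix $Q$. Start at a stopping time, at a scale $h\in[N^{-1/2},1]$ known at that time, and suppose that the gap has rescaled length at most $Q$. Outside an event of conditional probability $C_Q\exp(-c_Qn^{1/4})$, the following holds along every characteristic, for rescaled times $s\le1$ and as long as $g_2,g_4\le Q$. For $p=2,3,4$,
$$g_p(s)=g_p(0)+\int_0^s\Bigl(F_p+O\Bigl(\frac hn\sum_i|u_i|^p\Bigr)\Bigr)+O_Q\bigl(N^{-1/12}+n^{-1/8}\bigr).$$
The constant inside the integral does not depend on $Q$.
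\end{lemma}

\begin{proof}
While $g_2,g_4\le2Q$ we have $|u_i|\le(2Qn)^{1/4}$. So the term $h^{-1/2}N^{-1/3}$ contributes at most $C_Qh^{-1/2}N^{-1/3}n^{1/4}=C_QN^{-1/12}$ to \eqref{ito}. The martingales have quadratic variation at most $C_Qn^{-1/2}$, so they exceed $n^{-1/8}$ with probability at most $2\exp(-c_Qn^{1/4})$.

Take a union bound over starting points spaced $n^{-2}$ apart. Since $g_1$ is increasing and $v$ is Lipschitz, the distance between two characteristics grows at most by a constant factor. Thus every characteristic with $g_2,g_4\le Q$ stays within $Cn^{-2}$ of one from the net, and their $g_p$ differ by $O_Q(1/n)$.
\end{proof}

We begin with the macroscopic stage, where the perturbation is not small.

\begin{lemma}\label{macro}
There are $\Gamma\ge1$ and $\lambda\in(0,1/4)$ such that, for all small fixed $\Theta_0$ and $\vartheta$, the following hold w.h.p.
\begin{enumerate}
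\item[(i)] Until $\Theta$ first reaches $\vartheta$, we have $g_4\le C_\vartheta$ on $\{\theta\ge\vartheta\}$.
\item[(ii)] The first time $\sigma_0>t_1$ at which $\Theta=\Theta_0$ is less than $t_2$. At that time, $\Gamma^{-1}\le J\le\Gamma$ on $\{\theta\ge(1-2\lambda)\Theta_0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The gap at time $t_1$ gives $\Theta(t_1)\ge c$. Liquidity at $t_2$ gives $g_2\ge c/s$ on $G(t_2)$ for each fixed small $s$, so $\Theta(t_2)\to0$ in probability. At time $t_1$, a point within $s^\nu$ of an end of the gap has $g_2\ge cs^{1-2\nu}$. Since $\nu>1/2$, it follows that
\begin{equation}\label{start}
\text{the set }\{\theta(t_1,\cdot)>\vartheta/4\}\text{ is at distance at least }c_\vartheta\text{ from the particles.}
\end{equation}

\step1 Start characteristics from this set, and call each of them \emph{live} until $\theta$ reaches $\vartheta/4$. Apply Lemma \ref{char} with $h=1$. Since $F_4\le6g_2g_4$, Gronwall's inequality keeps $g_4\le C_\vartheta$ along live characteristics. So the lemma applies to them throughout, with an error that tends to $0$ uniformly. We omit this error below.

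With $\psi=g_4\theta^4$ and $N^{-1}\sum|u_i|^3\le\sqrt{g_2g_4}$, the lemma reads, in integrated form,
\begin{equation}\label{ode}
\dot\theta=-1+O(\theta),\qquad\dot\alpha=O(\sqrt{\theta\psi}),\qquad\dot\psi=2\alpha^2/\theta^2+O(\psi).
\end{equation}
The constants here do not depend on $\vartheta$.

In particular $\theta$ decreases when it is small. So a live characteristic that reaches a point with $\theta\ge\vartheta$ has never had $\theta\le\vartheta/2$. Consider the space-time set $\{\theta\ge\vartheta\}$, up to the first time when $\Theta=\vartheta$. It is connected, since its slices are intervals containing $\omega(t)$. The points of this set that lie on live characteristics form a subset that is open, by continuity of the flow, and closed, by the preceding remark. Hence they form the whole set, which proves (i).

\step2 Take $\vartheta\le\Theta_0/2$ and $t=\sigma_0$. By \eqref{ode}, $t-t_1\ge c$ when $\Theta_0$ is small. Let $z$ satisfy $\theta\ge\Theta_0/2$ and $\alpha^2\le\theta$ at time $t$, and follow its characteristic backwards. The constants in this step do not depend on $\Theta_0$.

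By \eqref{ode}, for $s\le t$,
$$\theta(s)\asymp\theta(t)+t-s,\qquad\psi(s)\le C\psi(t),\qquad\alpha(s)^2\le2\theta(t)+C\psi(t)\theta(s)^3 .$$
In particular $\theta(t_1)\ge c$. Then \eqref{start} gives $\psi(t_1)\le C$, and $g_4\ge g_2^2$ gives $\psi(t_1)\ge c$. So $\psi(t)\ge c$. For a small constant $\delta$,
$$\psi(t)\le C\psi(t-\delta)+C\int_{t-\delta}^t\frac{\alpha^2}{\theta^2}\le C\psi(t-\delta)+C+C\delta\,\psi(t).$$
Moreover $\psi(t-\delta)\le C_\delta$, because $\alpha^2\le\theta\psi$ and $\theta\ge c\delta$ up to time $t-\delta$. Choosing $\delta$ small, we obtain $2/\Gamma\le\psi(t)\le\Gamma$ for some constant $\Gamma\ge1$.

Thus $\Gamma^{-1}\le J\le\Gamma$ wherever $\theta\ge\Theta_0/2$ and $\alpha^2\le\theta/(2\Gamma)$. Put $\lambda=1/(30\Gamma^2)$. Starting from $\omega$ and using \eqref{cubic}, we see that the condition on $\alpha$ persists as long as $\theta\ge(1-2\lambda)\Theta_0$. This proves (ii).
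\end{proof}

Now define
$$\Theta_j=\Theta(\sigma_j),\qquad\sigma_{j+1}=\sigma_j+(1-\lambda)\Theta_j,\qquad n_j=N\Theta_j^2 .$$
Let $\sigma(K)$ be the first $\sigma_j$ with $\Theta_j<KN^{-1/2}$. Below, $\vr_K$ denotes quantities that tend to $0$ as $K\to\infty$, and the constants $C,c$ do not depend on $K$.

\begin{proposition}\label{scales}
Fix $\Theta_0$ small enough. With probability at least $1-\vr_K-o(1)$, the following hold up to time $\sigma(K)$.
\begin{enumerate}
\item[(i)] $\lambda/2\le\Theta_{j+1}/\Theta_j\le2\lambda$, and $\Theta\asymp\Theta_j$ on $[\sigma_j,\sigma_{j+1}]$.
\item[(ii)] On $\{\theta\ge\Theta/26\}$ we have $g_4\le C\Theta^{-4}$. After time $\sigma_1$ we also have $(2\Gamma)^{-1}\le J\le2\Gamma$ there.
\item[(iii)] $|G(t)|\asymp\Theta^{3/2}$, and the set $\{\theta\ge\Theta/2\}$ is at distance at least $c\Theta^{3/2}$ from the particles.
\item[(iv)] At least $cN\Theta^2$ particles lie within $|G(t)|/4$ of each end of the gap.
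\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that at time $\sigma_j$ we have $(2\Gamma)^{-1}\le J\le2\Gamma$ on the interval $S_j=\{\theta\ge(1-2\lambda)\Theta_j\}$. Work at scale $\Theta_j$. By \eqref{cubic}, $S_j$ has bounded length and $\alpha,g_4$ are bounded on it. By concavity of $\sqrt\theta$, the whole gap has bounded length.

Put $\vartheta=\lambda^2/200$ and $e_j=\Theta_j+N^{-1/12}+n_j^{-1/8}$. By Lemma \ref{char} and Gronwall's inequality, along every characteristic from $S_j$ the triple $(\theta,\alpha,J)$ stays within $Ce_j$ of the solution of \eqref{free}, as long as that solution has $\theta\ge\vartheta$. The constant depends only on $\Gamma$, $\lambda$ and \eqref{lip}.

Let $1-\lambda\le s\le1-\lambda^2/2$. The two points with initial value $\theta=s+\vartheta$ belong to $S_j$. At time $s$ their characteristics have $\theta=\vartheta+O(e_j)$. The characteristic from $\omega(\sigma_j)$ lies between them and has $\theta=1-s+O(e_j)$, which exceeds $26\vartheta$ by a fixed margin. Since $\theta$ is unimodal, $\Theta=1-s+O(e_j)$, and every point of $\{\theta\ge\Theta/26\}$ lies on a characteristic from $S_j$.

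This range of $s$ contains $[\sigma_{j+1},\sigma_{j+2}]$. On that time interval we therefore get (i), the bound on $g_4$, and the bounds on $J$ widened by $Ce_j$. The set $S_{j+1}$ is contained in $\{\theta\ge\Theta/26\}$. Moreover
$$\sum_je_j\le C\bigl(\Theta_0+N^{-1/12}\log N+K^{-1/4}\bigr).$$
So the induction, started by Lemma \ref{macro}(ii), continues for small $\Theta_0$ and large $K$. It fails with probability at most $\sum_jC\exp(-cn_j^{1/4})\le\vr_K$. On $[\sigma_0,\sigma_1]$ the characteristic from $\omega(\sigma_0)$ gives $\Theta\ge\lambda\Theta_0/2$. Thus the times before $\sigma_1$ are covered by Lemma \ref{macro}(i). This proves (i) and (ii).

The upper bound in (iii) follows from \eqref{cubic} and the concavity of $\sqrt\theta$. The other two claims in (iii) follow from $|\partial_zg_2|\le2\sqrt{g_2g_4}\le C\Theta^{-5/2}$ on $\{\theta\ge\Theta/26\}$.

For (iv), take $z>\omega$ with $g_2(z)=26/\Theta$. A particle on the left of the gap, or at distance more than $|G|/4$ from $z$, satisfies $|x_i-\omega|\le5|x_i-z|$. Together, such particles contribute at most $25/\Theta$ to $g_2(z)$. The remaining $r$ particles contribute at least $1/\Theta$, so $(r/N)g_4(z)\ge\Theta^{-2}$ by Cauchy--Schwarz. Hence $r\ge cN\Theta^2$. The left end is treated in the same way.
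\end{proof}

\section{Reduction to Hermitian Brownian motion}

Let $\sigma=\sigma(N^{1/100})$, and put
$$\tau=\Theta(\sigma)\asymp N^{-0.49},\qquad z_0=\omega(\sigma),\qquad\gamma=J(\sigma,z_0),\qquad X=M_\sigma-z_0 .$$
Let $W_s=W(\sigma+s)-W(\sigma)$, and let $y_i(s)$ be the ordered eigenvalues of $X+W_s$. Finally put
$$I(t)=\int_\sigma^tv(s,z_0)\,ds,\qquad\ell=N^{-0.48},\qquad\br Y=(Y^2+\ell^2)^{1/2}.$$
Inequalities between Hermitian matrices are meant in the sense of quadratic forms.

\begin{lemma}\label{form}
If $X,Y$ are Hermitian, $\|X\|\le C$ and $\pm(Y-X)\le\frac12\br X$, then $\br X\le C\log(1/\ell)\br Y$.
\end{lemma}

\begin{proof}
For $y\ge\ell$ put $P=(X^2+y^2)^{1/4}$. Then $Y-iy=P(U+E)P$, with $U$ unitary and $\|E\|\le1/2$. Hence
$$y(Y^2+y^2)^{-1}=\Im(Y-iy)^{-1}\le2(X^2+y^2)^{-1/2}.$$
Divide by $y$ and integrate over $y>\ell$. The left side is at least $\br Y^{-1}$, and the right side is at most $C\log(1/\ell)\br X^{-1}$. Taking inverses reverses the order.
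\end{proof}

\begin{proposition}\label{couple}
There is a bounded random variable $u$ such that w.h.p., uniformly in $0\le s\le3\tau$ and in $i$,
\begin{align}
|x_i(\sigma+s)-z_0-I(\sigma+s)-y_i(s)|&\le N^{-0.48}|y_i(s)|+N^{-0.8},\label{c1}\\
I(\sigma+s)&=us+o(N^{-3/4}).\label{c2}
\end{align}
\end{proposition}

\begin{proof}
Let $P=\br X^{-1/2}$. Then $\|P\|^2\le1/\ell$, and $\Tr P^2\le CN\log N$ by Lemma \ref{dens}. Chevet's inequality \cite{Ve} gives
$$\E\bigl[\|PW_sP\|\,\big|\,\FF_\sigma\bigr]\le C(s/N)^{1/2}\|P\|(\Tr P^2)^{1/2}\le C(\tau\log N/\ell)^{1/2}.$$
The norm $\|PW_sP\|$ is a submartingale, and the drift in \eqref{msde} adds at most $C\tau/\ell$ to it. So w.h.p. all the matrices $Y=X+W_s$ and $Y=M_{\sigma+s}-z_0$ satisfy $\pm(Y-X)\le N^{-0.004}\br X$.

Lemma \ref{form} gives $\br X\le C\log N\br Y$. Hence $\pm(Y-X)\le\frac12\br Y$, and the lemma with $X$ and $Y$ exchanged gives $\br Y\le C\log N\br X$.

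Since $\bf v$ is diagonal in the eigenbasis of $M$, \eqref{lip} is a matrix inequality. Combining it with these comparisons, we get for all $r,s\le3\tau$
\begin{equation}\label{vform}
\pm\bigl({\bf v}_{\sigma+r}-v(\sigma+r,z_0)\bigr)\le C\log^2N\,\br{X+W_s}+CN^{-1/3}.
\end{equation}
Integrate over $r\le s$. Then $M_{\sigma+s}-z_0-I(\sigma+s)$ lies between $f_-(X+W_s)$ and $f_+(X+W_s)$, where
$$f_\pm(y)=y\pm C\tau\bigl(\log^2N\,\br y+N^{-1/3}\bigr).$$
Both functions are increasing, so Weyl's monotonicity theorem gives \eqref{c1}.

For \eqref{c2}, let $\Pi$ be the spectral projection of $X$ onto $[-\ell,\ell]$. Its rank is at least $cN\tau^2$, by Proposition \ref{scales}(iii) and (iv). Put
$$\phi(s)=\Tr\bigl(\Pi(M_{\sigma+s}-M_\sigma)\bigr)/\Tr\Pi .$$
The martingale part of $\phi$ is a Brownian motion of diffusivity at most $C/(N\tau)^2$. On $[0,3\tau]$ it has size $N^{-1}\tau^{-1/2}\asymp N^{-0.755}$. Together with \eqref{vform} for $s=0$, this gives $\phi(s)=I(\sigma+s)+o(N^{-3/4})$.

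On the other hand, condition on $\FF_\sigma$ and $M_{\sigma+3\tau}$. By \eqref{grad}, $M$ is then the linear interpolation of its end values, plus a Hermitian Brownian bridge, plus a term of norm $O(\tau^2)$. So $\phi$ is linear up to $o(N^{-3/4})$. Take $u=I(\sigma+3\tau)/(3\tau)$.
\end{proof}

The random centre of the cusp is given by
\begin{equation}\label{centre}
T=\sigma+\tau,\qquad\Lambda(t)=z_0+\bigl(u-g_1(\sigma,z_0)\bigr)(t-\sigma).
\end{equation}
Here $T$ and $\gamma$ are $\FF_\sigma$-measurable. By Lemma \ref{dens} and Proposition \ref{scales}(iii), $g_1(\sigma,z_0)=O(\log N)$.

\begin{proposition}\label{local}
The point processes
$$\bigl\{\gamma^{-1/4}N^{3/4}(x_i(t)-\Lambda(t))\bigr\},\qquad t=T+\gamma^{1/2}N^{-1/2}s,$$
are w.h.p. within $o(1)$, on bounded sets, of point processes whose conditional correlation functions given $\FF_\sigma$ converge to those of $\PP$. The convergence is locally uniform in the positions and in distinct times $s$.
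\end{proposition}

\begin{proof}
By Proposition \ref{couple} it suffices to treat the points $y_i(s)+g_1(\sigma,z_0)s$. The argument is a steepest descent like those of \cite{TW,NV}, with bounds that are uniform for our mesoscopic data.

Work at scale $\tau$, so that $n=N\tau^2\to\infty$. The eigenvalues $\xi_j$ of $X$ satisfy
$$|\xi_j|\ge c,\qquad\frac1n\sum\xi_j^{-2}=1,\qquad\frac1n\sum\xi_j^{-3}=0,\qquad\frac1n\sum\xi_j^{-4}=\gamma\asymp1 .$$
Put
$$f(w)=\frac1n\sum_j\Bigl(\log\Bigl(1-\frac w{\xi_j}\Bigr)+\frac w{\xi_j}+\frac{w^2}{2\xi_j^2}\Bigr),\quad
E_{t,y}(w)=nf(w)+\frac{n(w-y)^2}{2t}-\frac{nw^2}2 .$$
The eigenvalues of $X+W_s$ form a determinantal process with a known kernel \cite{Jo,TW,NV}. After the shift by $g_1s$ and a conjugation, this kernel is
$$-{\bf 1}_{s>t}\sqrt{\frac n{2\pi(s-t)}}\,e^{-\frac{n(x-y)^2}{2(s-t)}}
+\frac n{(2\pi i)^2\sqrt{st}}\int_{i\R}dw\oint dz\,\frac{e^{E_{t,y}(w)-E_{s,x}(z)}}{w-z}.$$
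The $z$-contour surrounds the $\xi_j$ positively and does not cross $i\R$. We open it into the four rays with arguments $\pm\pi/6$ and $\pm5\pi/6$.

Let $\chi(\zeta)=\Re(\log(1-\zeta)+\zeta+\zeta^2/2)$. For real $q$,
$$q\,\partial_q\chi(iq)=-\frac{q^4}{1+q^2},\qquad q\,\partial_q\chi(qe^{\pm i\pi/6})=\frac{q^4}{2|1-qe^{i\pi/6}|^2}.$$
So $-\chi(iq)$ and $\chi(qe^{\pm i\pi/6})$ are at least $c\min(q^4,q^2)$. Summing over $j$ and using $|\xi_j|\ge c$, we get
$$\Re f(w)\le-c\min(|w|^4,|w|^2),\qquad\Re f(z)\ge c\min(|z|^4,|z|^2)$$
on the two contours. Near the origin, $f(w)=-\gamma w^4/4+O(|w|^5)$.

Now substitute $w=(n\gamma)^{-1/4}\hat w$, $t=1+(\gamma/n)^{1/2}\hat t$ and $y=\gamma^{1/4}n^{-3/4}\hat y$, and likewise for $z,s,x$. Then $E_{t,y}(w)\to-\hat w^4/4-\hat t\hat w^2/2-\hat y\hat w$. The bounds above dominate the integrand, and $1/(w-z)$ is integrable at the origin. So the rescaled kernel converges to \eqref{pearcey}, locally uniformly.
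\end{proof}

We must also know that $(T,\Lambda)$ locates the $k$-th gap down to the microscopic scale.

\begin{lemma}\label{track}
With probability at least $1-\vr_K-o(1)$, for all $t\in[\sigma,\sigma(K)]$,
$$T-t\asymp\Theta(t),\qquad|\omega(t)-\Lambda(t)|\le C\Theta(t)^{3/2}.$$
\end{lemma}

\begin{proof}
For $\sigma_j\ge\sigma$ put $T_j=\sigma_j+\Theta_j$ and
$$\Lambda_j(t)=\omega(\sigma_j)-g_1(\sigma_j,\omega(\sigma_j))(t-\sigma_j)+I(t)-I(\sigma_j).$$
For the first of these indices, $T_j=T$ and $\Lambda_j=\Lambda+o(N^{-3/4})$.

Follow the characteristic from $\omega(\sigma_j)$ until $\sigma_{j+1}$, at scale $h=\Theta_j$. By the proof of Proposition \ref{scales} it has $\theta\ge\Theta/2$, so $|u_i|\le C$. The martingales in \eqref{ito}, for $1\le p\le4$, now have quadratic variation $O(n_j^{-2})$. They are at most $n_j^{-7/8}$ outside an event of probability $C\exp(-cn_j^{1/4})$.

The drift errors are $O(N^{-1/12})$. For $p=1$ this uses $n_j^{-1}\sum|u_i|\le Ch^{-1/2}\log N$, which follows from Lemma \ref{dens}. The same bound shows that, in the original units, these characteristics have speed $O(\log N)$ and stay within $O(\tau\log N)$ of $z_0$. So replacing $v(t,z)$ by $v(t,z_0)$ changes the rescaled velocity by $O(N^{-1/12})$.

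Put $\delta_j=n_j^{-7/8}+N^{-1/12}$. In rescaled units, $g_1$, $\alpha$ and $\theta+s$ vary by $O(\delta_j)$ along the characteristic, and the characteristic stays within $O(\delta_j)$ of $\Lambda_j$. By \eqref{inz} and $J\ge c$, the point $\omega(\sigma_{j+1})$ is within $O(\delta_j)$ of its end point. In the original units, therefore,
$$|T_{j+1}-T_j|\le C\delta_j\Theta_j,\qquad|\Lambda_{j+1}-\Lambda_j|\le C\delta_j\Theta_j^{3/2}\ \text{ on }[\sigma_{j+1},\sigma(K)].$$
We have $\Theta_j=(n_j/N)^{1/2}$, and the $n_j$ decrease geometrically from at most $N^{0.02}$ to about $K^2$. Hence $\sum_j\delta_jn_j^{3/4}\le C$. It follows that $|T-T_j|\le CN^{-1/2}$, and that $|\Lambda-\Lambda_j|\le CN^{-3/4}$ on $[\sigma_j,\sigma_{j+1}]$. For large $K$, the lemma now follows from Proposition \ref{scales}(i) and (iii).
\end{proof}

\section{The position of the cusp is deterministic}

Let $x'$ be an independent copy of the ensemble, with parameters $T',\Lambda',\gamma'$.

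\begin{lemma}\label{tight}
The following random variables are tight:
$$N^{1/2}(T-T'),\qquad N^{3/4}(\Lambda-\Lambda')(T),\qquad N^{1/4}(\dot\Lambda-\dot\Lambda').$$
\end{lemma}

\begin{proof}
Fix a large $K$, and work on the events of Proposition \ref{scales} and Lemma \ref{track} for both copies. Let $z_1<\dots<z_{2N}$ be the union. As long as the gaps $G(t)$ and $G'(t)$ overlap, their intersection is $(z_{2k},z_{2k+1})$. By (L1) and regularity, this intersection has length at least $c$ at time $t_1$.

Let $w=AK^{3/2}N^{-3/4}$, with $A$ a large constant. Let $t^*$ be the first time in a grid of mesh $N^{-3}$, starting at $t_1$, at which $z_{2k+1}-z_{2k}\le w$. This time is determined by the unions. By \eqref{apriori} the gaps overlap up to $t^*$, and at $t^*$ the overlap has length in $[w/2,w]$. By Proposition \ref{scales}(iii), $t^*$ precedes both $\sigma(K)$ and $\sigma'(K)$.

Let $r=\lfloor cK^2\rfloor$. By (L2), outside an event of probability $4e^{-r/2}$, both colours occur at time $t^*$ among $z_{2k+1},\dots,z_{2k+r}$ and among $z_{2k-r+1},\dots,z_{2k}$. If, say, $x_{k+1}<x'_{k+1}$, this forces $x'_{k+1}<x_{k+r}$. By Proposition \ref{scales}(iv), the right ends of the two gaps then differ by at most $\frac14\max(|G|,|G'|)$. The same is true of the left ends.

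So the overlap has length at least $\frac12\max(|G|,|G'|)$, and both gaps have length $\asymp w$. In particular $t^*$ is later than $\sigma$ and $\sigma'$. Lemma \ref{track} gives
$$T-t^*\asymp w^{2/3}\asymp T'-t^*,\qquad|\Lambda(t^*)-\Lambda'(t^*)|\le Cw .$$
Repeat the argument with $Aw$ in place of $w$. For large $A$, the two times obtained are at least $N^{-1/2}$ apart. Since $\Lambda-\Lambda'$ is affine, the three variables are bounded by a constant depending on $K$, with probability at least $1-\vr_K-o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $t_N$ and $\gamma_N$ be medians of $T$ and $\gamma$. Let $\Lambda_N$ be the affine function whose value at $t_N+sN^{-1/2}$, for $s=0$ and $s=1$, is a median of the value of $\Lambda$ at that time. By Lemma \ref{tight}, the variables
$$\hat T=N^{1/2}(T-t_N),\qquad Z_s=N^{3/4}(\Lambda-\Lambda_N)(t_N+sN^{-1/2})\quad(s=0,1)$$
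are tight. We show that they tend to $0$ in probability, and that $\gamma-\gamma_N$ does too.

Fix $s\in\{0,1\}$ and consider the point process $\{N^{3/4}(x_i-\Lambda_N)\}$ at time $t_N+sN^{-1/2}$. By Proposition \ref{local}, along a subsequence it converges jointly with $(\gamma,\hat T,Z_s)$. Keeping the same letters for the limits, the limiting point process is
$$\Xi=Z_s+\gamma^{1/4}\PP(\rho),\qquad\rho=\gamma^{-1/2}(s-\hat T).$$
Given $(\gamma,\hat T)$, the process $\PP$ is a Pearcey process. The shift $Z_s$ may depend on $\PP$.

By Lemma \ref{count}, for fixed $1\le p<p'\le2$ and $y\to\infty$, in probability,
$$\Xi([py,p'y])=\Phi(p'y)-\Phi(py)+o(y^{1/3}),$$
where, with absolute constants $c_1,c_2>0$,
$$\Phi(x)=c_1\gamma^{-1/3}x^{4/3}+c_2\rho\gamma^{-1/6}x^{2/3}-\tfrac43c_1\gamma^{-1/3}Z_s\,x^{1/3}.$$
The dependence of $Z_s$ on $\PP$ is harmless here. Rounding $Z_s$ up and down to a grid of mesh $\vr$ encloses the count between counts of intervals that do not depend on $\PP$, at a cost of $O(\vr y^{1/3})$.

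Let $\Xi'$ be the corresponding limit for the second copy. Consider the event $\cal E$ that $(\gamma,\hat T,Z_s)$ differs from its independent copy. On $\cal E$, the difference $\Phi-\Phi'$ has a nonzero leading term of order $x^{4/3}$, $x^{2/3}$ or $x^{1/3}$. Cut $I=[y,2y]$ into $m$ equal intervals $I_j$. As $y\to\infty$, on $\cal E$ the numbers $\DD(I_j)=\Xi(I_j)-\Xi'(I_j)$ become large, have the same sign, and are within a factor $2$ of each other. Thus, with probability tending to $\BP({\cal E})$ or more,
$$\DD(I)^2>\frac m3\sum_j\bigl(1+\DD(I_j)^2\bigr).$$
Lemma \ref{subadd} passes to the limit $N\to\infty$ for all $y$ outside a countable set. It gives $\BP({\cal E})\le Cm^{-1/4}$ for every $m$. So $\gamma$, $\hat T$ and $Z_s$ are constant in the limit. By the choice of medians, $\hat T=Z_s=0$ and $\gamma=\lim\gamma_N$.

This holds for every subsequential limit. Since $\Lambda-\Lambda_N$ is affine, we may replace $(T,\Lambda,\gamma)$ by $(t_N,\Lambda_N,\gamma_N)$ in Proposition \ref{local}, which gives (b).

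For $t\le\sigma$, Proposition \ref{scales} gives $T-t\asymp\Theta(t)$ and $|G(t)|\asymp\Theta(t)^{3/2}$. Together with \eqref{apriori} and \eqref{centre}, this gives (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Condition \eqref{conj} holds for any choice of times. By \eqref{apriori}, if $t_1$ is small then $x_{k+1}(t_1)-x_k(t_1)\ge\delta/2$ w.h.p.

Apply Lemma \ref{comp}(i) on $[0,1]$, with $q=-\kappa^2$, to the block of labels $(k-\delta N,k]$. The comparison ensemble has coinciding end points, so at time $t_1$ it is a scaled GUE spectrum. Hence $x_k-x_{k-sN}\le Cs^{2/3}$ w.h.p. The block $(k,k+\delta N]$ is treated in the same way. So the gap at time $t_1$ is regular.

Next apply the lemma to the block $(k-\delta N,k+\delta N]$. Let the comparison ensemble start from $\pm L$, with equal multiplicities, and end at $0$. At time $t$ it is the spectrum of
$$\frac{\sin\kappa(1-t)}{\sin\kappa}\operatorname{diag}(\pm L)+\Bigl(\frac{\sin\kappa t\,\sin\kappa(1-t)}{\kappa\sin\kappa}\Bigr)^{1/2}W',$$
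where $W'$ is a GUE matrix of size $2\delta N$ with entries of variance $1/N$. As $t\to1$, the source is of order $1-t$, while the Gaussian part is of order $\sqrt{1-t}$. So for $t$ close to $1$ the model is in its one-interval phase, where the limiting density is continuous and positive at the origin \cite{ABK}. Hence the ensemble is liquid at $k$ at all such times, and Theorem \ref{T2} applies.
\end{proof}

\section{Appendix: counting the points of the Pearcey process}

\begin{lemma}\label{count}
Fix $s$, and let $y\to\infty$ with $a<b$ and $a,b\asymp y$. The number of points of $\PP(s)$ in $[a,b]$ has variance $O(\log y)$ and mean $F(b)-F(a)+o(1)$, where
$$F(x)=\frac{3\sqrt3}{8\pi}x^{4/3}+\frac{\sqrt3\,s}{4\pi}x^{2/3}.$$
\end{lemma}

\begin{proof}
Dai, Xu and Zhang \cite{DXZ} prove that the number of points in $(-x,x)$ has mean $2F(x)+o(1)$ and variance $O(\log x)$; their parameter is $\rho=-s$. The process is symmetric under reflection, which gives the mean. The count in $[a,b]\cup[-b,-a]$ has variance $O(\log y)$. It remains to bound the covariance of its two halves, which equals
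$$-\int_a^b\int_{-b}^{-a}\K(s,x;s,x')\K(s,x';s,x)\,dx'dx .$$

Put $\phi_x(z)=z^4/4+sz^2/2+xz$, and let
$$P(x)=\int_{i\R}e^{-\phi_x(w)}dw,\qquad Q(x)=\int_{\cal X}e^{\phi_x(z)}dz .$$
Integration by parts in \eqref{pearcey} shows that $(x-x')\K(s,x;s,x')$ is a linear combination of the products $Q^{(j)}(x)P^{(i)}(x')$ with $i+j\le2$.

The large-$x$ behaviour of these Pearcey integrals is classical; see \cite{BK}. Both are governed by the two non-real critical points of $\phi_x$. These have modulus $\asymp|x|^{1/3}$ and the same value of $\Re\phi_x$, and $|\phi_x''|\asymp|x|^{2/3}$ there. The exponential factors cancel in a product, so
$$P^{(i)}(x)Q^{(j)}(x)=O\bigl(|x|^{(i+j-2)/3}\bigr).$$
The integrand above is therefore $O(y^{-2})$, and the covariance is $O(1)$.
\end{proof}

\end{document}
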